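# Periodic Y-systems have modular Nahm sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Nahm sum of every periodic Y-system of skew-symmetric cluster type is a modular function for a congruence subgroup, after multiplication by the power of $q$ given by the dilogarithm identity of the system. This proves Mizuno's conjecture in the skew-symmetric case. It also proves the folklore conjecture that the Nahm sum of $C(X)\otimes C(Y)^{-1}$ is modular for all Dynkin diagrams $X,Y$ of type ADET.

## 1. Introduction

Nakanishi and Tateo [NT] proved periodicity and dilogarithm identities for sine-Gordon Y-systems, and suggested that periodicities of seeds are tied to rational conformal field theories. A dilogarithm identity produces the central charge of such a theory. We show that periodicity also forces the modularity expected of its characters.

Write $e(x)=e^{2\pi \mathrm i x}$, $q^s=e(s\tau)$, $[x]_+=\max(x,0)$, and $(q)_n=\prod_i(q;q)_{n_i}$ for $n\in\mathbb N^r$. Let $r_i\ge1$ and $n_{ij;t}$ ($1\le i,j\le r$) be integers, with $n_{ij;t}=0$ unless $0<t<r_i$. Consider the Y-system
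$$Y_i(u)Y_i(u-r_i)=\prod_{j,t}Y_j(u-t)^{[n_{ij;t}]_+}\,(1+Y_j(u-t))^{-n_{ij;t}}.\tag{1.1}$$
Put $A_\pm(z)=\operatorname{diag}(1+z^{r_i})-\big(\sum_t[\pm n_{ij;t}]_+z^t\big)_{ij}$. By [M1, M2], the system comes from a skew-symmetric cluster algebra exactly when
$$A_+(z)A_-(z^{-1})^T=A_-(z)A_+(z^{-1})^T.\tag{1.2}$$
We call it *periodic* if (1.2) holds and every solution in every semifield is periodic in $u$. Set
$$A_\pm=A_\pm(1),\qquad K=A_+^{-1}A_-,\qquad L=A_+^{-1}\mathbb Z^r,\qquad L^*=A_+^T\mathbb Z^r .$$
For a periodic system $K$ is symmetric and positive definite. For a coset $s\in\mathbb Z^r/L^*$ define
$$f_s(\tau)=\sum_{n\in s\cap\mathbb N^r}\frac{q^{nKn/2}}{(q)_n}.$$
The sum of the $f_s$ is the Nahm sum of $K$. Let $(z_i)$ be the unique solution in $(0,1)^r$ of $1-z_i=\prod_jz_j^{K_{ij}}$. Put $\kappa=\frac6{\pi^2}\sum_i\mathscr L(1-z_i)$, where $\mathscr L$ is the Rogers dilogarithm.

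**Theorem 1.** *For every periodic Y-system and every $s$, the function $q^{-\kappa/24}f_s$ is a modular function for a congruence subgroup of $SL_2(\mathbb Z)$.*

**Corollary 2.** *Let $X,Y$ be Dynkin diagrams of type A, D, E or T (tadpole), with Cartan matrices $C(\cdot)$, ranks $r(\cdot)$ and Coxeter numbers $h(\cdot)$. Then*
$$q^{-\frac{r(X)r(Y)h(X)}{24(h(X)+h(Y))}}\sum_n\frac{q^{\,n(C(X)\otimes C(Y)^{-1})n/2}}{(q)_n}$$
*is a modular function for a congruence subgroup.*

Theorem 1 also covers the sine-Gordon and reduced sine-Gordon systems [NT, NS], the level-restricted systems of all untwisted quantum affine algebras, and the Zamolodchikov periodic quivers of Galashin and Pylyavskyy (see the list in [M1]).

**Previous results.** Theorem 1 was conjectured by Mizuno ([M1], and (P2) in [M2]). He established it for $r=1$, and for the full Nahm sum for $r=2$. Corollary 2 is the folklore conjecture stated as Conjecture 1.1 in [WW]. Its known cases were proved family by family. They include:

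- $(A_1,T_r)$, by Andrews–Gordon, and $(A_{2k-1},T_r)$, by Creutzig–Garner;
- $(T_1,T_r)$, by Stembridge, and $(A_1,D_r)$, by Warnaar;
- $(T_1,D_r)$ [WW] and $(T_r,T_1)$ [Ta], both in 2026;
- $(X,A_r)$ with $X$ of type ADE, through fermionic formulas for parafermion characters (Lepowsky–Primc, Georgiev, Butorac–Kožić–Primc).

See [WW] for references on the first three items. We do not treat Mizuno's conjecture with a nontrivial symmetrizer, and we do not determine the level.

**Method.** Section 4 expresses $f_s(\gamma\tau)$ through fixed $q$-series and integrals of Faddeev's quantum dilogarithm. Section 5 identifies these integrals with twisted traces on a quantum cluster algebra. Section 3 shows that such traces satisfy a single differential equation, independent of $\gamma$, with vanishing $p$-curvatures. So the functions $q^{-\kappa/24}f_s$ and their transforms span a finite-dimensional space, and the unbounded denominators theorem applies.

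The link between $q$-series and traces of cluster transformations goes back to [CNV, KT]. The use of state integrals as modular cocycles follows Garoufalidis–Kashaev, Garoufalidis–Zagier and Garoufalidis–Wheeler. The operators in Section 5 are variants of those of Fock–Goncharov and [KN], and their kernel classes are modelled on those of Cordero–Gröchenig–Nicola–Rodino. Section 3 adapts the Hattori–Stallings trace and its Frobenius congruence.

Throughout, $M=K-1$ and $\delta_i$ is the standard basis of $\mathbb Z^r$. The integer $N$ is even and sufficiently divisible, and it depends only on the Y-system.

## 2. The cluster automorphism

### 2.1 Positivity

By [M1, Theorem 5.5] there is a vector $\mathbf v>0$ with $A_\pm^T\mathbf v>0$. The off-diagonal entries of $A_\pm$ are nonpositive. Choosing $j$ to maximize $t_j/\mathbf v_j$, we get:
$$\text{if } t\in\mathbb R^r \text{ has a positive entry, then } (A_+^Tt)_j>0 \text{ and } (A_-^Tt)_j>0 \text{ for some } j.\tag{2.1}$$
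So $A_-$ and all $A_++sA_-$ with $s\ge0$ are invertible. By (1.2), $K$ is symmetric, and hence positive definite.

The diagonal entries of (1.2) are symmetric Laurent polynomials with constant term $2$. So $A_-A_+^T$ has even diagonal, and
$$Kn\in\mathbb Z^r,\qquad nKn\in2\mathbb Z\qquad(n\in L^*).\tag{2.2}$$

### 2.2 An automorphism of finite order

By [M2, §2.2], system (1.1) is realized by a quiver with vertices $(i,t)$, $0\le t<r_i$. One time step mutates at all vertices $(i,0)$ and then shifts $t$ cyclically.

Let $\Lambda_0$ be the lattice with basis $\varepsilon_{i,t}$ and the skew form of this quiver, and put $\varepsilon_i=\varepsilon_{i,0}$. Then $\langle\varepsilon_i,\varepsilon_{j,t}\rangle=n_{ji;t}$. The monomial part of a time step is the isometry
$$g\varepsilon_{j,t-1}=\varepsilon_{j,t}+\sum_i[n_{ji;t}]_+\varepsilon_i\quad(0<t<r_j),\qquad g\varepsilon_{j,r_j-1}=-\varepsilon_j .$$
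For $s_j=\sum_t\varepsilon_{j,t}$ we have
$$(1-g)s_j=\sum_i(A_+)_{ji}\varepsilon_i,\qquad\langle\varepsilon_i,s_j\rangle=(A_--A_+)_{ji}.\tag{2.3}$$
Eliminating the $\varepsilon_{j,t}$ with $t>0$ gives $\Lambda_0/(1-g)\Lambda_0\cong\mathbb Z^r/L^*$, with $\varepsilon_i\mapsto\delta_i$. So $1-g$ is invertible over $\mathbb Q$, and
$$\langle\varepsilon_i,(1-g)^{-1}\varepsilon_j\rangle=M_{ij}.\tag{2.4}$$

Quantum tori have the product $X^vX^{v'}=q^{\langle v,v'\rangle/2}X^{v+v'}$. Put
$$E(x;q)=(-q^{1/2}x;q)_\infty=\sum_{n\ge0} \frac{q^{n^2/2}x^n}{(q)_n}.$$
The quantum time step is $\varphi=\operatorname{Ad}\big(\prod_iE(X^{\varepsilon_i};q)\big)\circ g$; see [KN, §3.3].

**Lemma 3.** *The form and $g$ extend to a lattice $\Lambda\supset\Lambda_0$, with a nondegenerate rational form, such that:*

1. *pairing with $\Lambda_0$ maps $\Lambda$ onto $\operatorname{Hom}(\Lambda_0,\mathbb Z)$;*
2. *$1-g$ is invertible on $\Lambda_{\mathbb Q}$;*
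3. *$\varphi^P=1$ for some $P\geq1$ on the skew field of the quantum torus of $\Lambda$.*

*Proof.* Embed $\Lambda_0\otimes\mathbb Q$ as a coisotropic subspace of a symplectic space $\mathbb V$, and let $\mathfrak r$ be its radical. Extend $g$ by Witt's theorem. Since $\mathbb V/(\Lambda_0\otimes\mathbb Q)\cong\mathfrak r^*$, (2) holds for every extension. Work first with all $v\in\mathbb V$ such that $\langle\Lambda_0,v\rangle\subset\mathbb Z$.

Let $P$ be a period of the Y-seed. Decompose each mutation according to its tropical sign. This writes $\varphi^P=\operatorname{Ad}(\Pi)\circ g_1$, where $\Pi$ is a product of quantum dilogarithms and $g_1$ is a linear isometry fixing $\Lambda_0$ pointwise. The quantum dilogarithm identity of a period (Keller; see [KN, §3.4]) says that $\Pi=1$.

The map $g_1-1$ takes values in $\mathfrak r$, so it has square zero. Isometries fixing $\Lambda_0$ pointwise commute with $\operatorname{Ad}E(X^{\varepsilon_i};q)$. Hence $g_1=\varphi^P$ commutes with $g$. Replacing $g$ by $g\,(1-(g_1-1)/P)$ gives (3).

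Finally, take any full lattice containing $\Lambda_0$ and satisfying (1). Adding a sufficiently fine multiple $\frac1m(\mathfrak r\cap\Lambda_0)$ makes it $g$-stable. ∎

Put
$$Q(v)=-\tfrac12\langle v,(1-g)^{-1}v\rangle,\qquad \pi(v)_i=\langle(1-g)^{-1}\varepsilon_i,v\rangle .$$
By (2.3), $\pi(\Lambda)=L$. With $n\varepsilon=\sum n_i\varepsilon_i$, direct expansion gives
$$\tfrac12\langle v,v'\rangle+Q(v+v')=\tfrac12\langle gv',v\rangle+Q(v+gv'),\tag{2.5}$$
$$\tfrac12\langle n\varepsilon,v\rangle+Q(n\varepsilon+v)=Q(v)-\tfrac12nMn+n\cdot\pi(v).\tag{2.6}$$

Define a piecewise linear homeomorphism of $\Lambda_{\mathbb R}$ by
$$\chi(z)=gz-\sum_i[\langle\varepsilon_i,gz\rangle]_+\,\varepsilon_i .$$
At $q=1$, if $X^v$ tropicalizes to $\langle v,z\rangle$, then $\varphi(X^v)$ tropicalizes to $\langle v,\chi^{-1}z\rangle$. So $\chi^P=1$.

**Lemma 4.** *The only fixed point of $\chi$ is $0$. Every closed convex $\chi$-invariant cone is a linear subspace.*

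*Proof.* Suppose $\chi z=z$, and put $y_i=\langle\varepsilon_i,z\rangle=\langle\varepsilon_i,gz\rangle$. Then $(1-g)z=-[y]_+\varepsilon$. By (2.4), $y=-M[y]_+$, that is, $K[y]_+=[-y]_+$. Pairing with $[y]_+$ gives $[y]_+=0$, so $z=0$.

A closed convex cone that is not a subspace meets the unit sphere in a closed disc. If it were invariant, Brouwer's theorem would give a fixed ray. Since $\chi^P=1$, this would be a ray of fixed points. ∎

### 2.3 Theta functions

By Lemma 3(1), $\Lambda$ is the lattice of a quantum seed with invertible frozen variables. We use the following results of Davison and Mandel [DM, Theorems 1.1 and 1.2], which quantize those of Gross–Hacking–Keel–Kontsevich. Let $\mathcal N$ be the cone spanned by the $\varepsilon_{i,t}$. There are bar-invariant series $\vartheta_p$, for $p\in\Lambda$, with these properties.

- The series $\vartheta_p$ has leading term $X^p$, and its exponents lie in $p+\sum\mathbb N\varepsilon_{i,t}$. It equals $X^p$ on $\Lambda^+=\{p:\langle\varepsilon_{i,t},p\rangle\ge0\text{ for all }i,t\}$.
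- The structure constants lie in $\mathbb Z[q^{\pm1/N}]$. The function $\vartheta_{p+p'}$ occurs in $\vartheta_p\vartheta_{p'}$, and every $\vartheta_{p''}$ that occurs has $p''\in p+p'+\mathcal N$.
- The set $\Theta$ of $p$ for which $\vartheta_p$ is a Laurent polynomial is the set of lattice points of a convex cone. These $\vartheta_p$ form a basis of an algebra.
- Mutation permutes theta functions by the tropical mutation map. In our case $\chi\Theta=\Theta$ and $\varphi(\vartheta_p)=\vartheta_{\chi(p)}$.

Since $\Theta\supset\Lambda^+$, Lemma 4 gives $\Theta=\Lambda$.

Let $k=\mathbb Q(\mu_N)(q^{1/N})$. Let $\mathbb T$ be the quantum torus of $\Lambda$ over $k$, and put $\mathcal A=\bigoplus_pk\vartheta_p\subset\mathbb T$.

We also need finitely many twists of $\varphi$. For each $l'\in L/\mathbb Z^r$, choose a character $\psi$ of $\Lambda$ of finite order that is trivial on $(1-g)\Lambda_0$ and has $\psi(\varepsilon_i)=e(l'_i)$. Let $g$ act on $\mathbb T$ by $X^v\mapsto\psi(v-gv)X^{gv}$, and define $\varphi$ as before. Then
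$$\varphi(\vartheta_p)=\psi(p-gp)\,\vartheta_{\chi(p)}.$$
Enlarge $P$ and $N$ so that $\varphi^P=1$ and $\psi^N=1$ for every $l'$. In Sections 3 and 5, one such twist is fixed.

## 3. A differential equation for twisted traces

Let $\partial=q\,d/dq$. A *twisted trace* is a $k$-linear map $\lambda$ with $\lambda(ab)=\lambda(\varphi(b)a)$. It is $\varphi$-invariant.

A *model* is a $k$-algebra $\mathcal W$ equipped with:

- a homomorphism $\mathbb T\to\mathcal W$;
- an automorphism $\varphi$ with $\varphi^P=1$, compatible with $\varphi$ on $\mathcal A$;
- a derivation $D$ that extends $\partial$ and commutes with $\varphi$.

If $\lambda:\mathcal W\to k$ is a twisted trace, then so is $\nabla\lambda=\partial\circ\lambda-\lambda\circ D$.

**Theorem 5.** *Let $(\mathcal W_\gamma)$ be any family of models. Let $\mathbf t_\gamma$ be a twisted trace on $\mathcal W_\gamma$ with values in a differential $k$-algebra, and suppose that $\partial\mathbf t_\gamma=\mathbf t_\gamma D$. Then there are finitely many $a_i\in\mathcal A$, linear forms $\lambda_i:\mathcal A\to k$ and a matrix $\Gamma$ over $k$, all independent of $\gamma$, such that*
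$$\mathbf t_\gamma(a)=\sum_i\lambda_i(a)\mathbf t_\gamma(a_i)\quad(a\in\mathcal A),\qquad\partial\mathbf t_\gamma(a_j)=-\sum_i\Gamma_{ij}\mathbf t_\gamma(a_i).$$
*This differential system is regular singular at $q=0$, with finite local monodromy.*

### 3.1 A filtration

Let $\xi\in\operatorname{Hom}(\Lambda,\mathbb Z)$ be nonpositive on $\mathcal N$. If $\vartheta_{p''}$ occurs in $\vartheta_p\vartheta_{p'}$, then applying $\varphi^j$ gives
$$\xi(\chi^jp'')\le\xi(\chi^jp)+\xi(\chi^jp').\tag{3.1}$$
Taking $p''=p+p'$ shows that $\xi\circ\chi^j$ is convex. The set where all these functions are nonpositive is a closed convex invariant cone inside $\mathcal N$. By Lemma 4 it is $\{0\}$.

So for each real $p\ne0$ there are an index $j$ and a spanning set of such forms $\xi$ that are positive at $\chi^jp$. By compactness, one finite set of forms serves for all $p$. Using it, put
$$\Delta(p)=\big([\xi(\chi^jp)]_+\big)_{\xi,\ j\bmod P}.$$
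The map $\Delta$ is injective, piecewise linear and homogeneous, and $\Delta(\chi p)$ is a permutation of $\Delta(p)$.

If $j$ is prime to $P$, then $\chi^j$ fixes only $0$. Hence $\|\Delta(\chi^jp)-\Delta(p)\|\ge\epsilon\|p\|$ for some $\epsilon>0$. The entries of this difference sum to zero, so
$$\{p\in\Lambda:\Delta(\chi^jp)\le\Delta(p)+C\}\ \text{ is finite for every } C.\tag{3.2}$$

By (3.1), $\Delta$ defines a multi-filtration of $\mathcal A$. In $\operatorname{gr}\mathcal A$, the product $\vartheta_p\vartheta_{p'}$ is either zero or a multiple of the unique $\vartheta_{p''}$ with $\Delta(p'')=\Delta(p)+\Delta(p')$. By bar-invariance, the $\vartheta_p$ commute there up to nonzero scalars. Apply Gordan's lemma on cones where $\Delta$ is linear. It shows that finitely many $\vartheta_p$, with $p\neq0$, generate $\operatorname{gr}\mathcal A$.

**Lemma 6.** *For $j$ prime to $P$, the span of the elements $ab-\varphi^j(b)a$ has finite codimension in $\mathcal A$.*

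*Proof.* It suffices to prove this in $\operatorname{gr}\mathcal A$, graded by total degree. Let $\vartheta_p$ be a generator. Then $\prod_{i\bmod P}\varphi^i(\vartheta_p)=0$ in $\operatorname{gr}\mathcal A$. Otherwise this product would be a multiple of some $\vartheta_{p'}$ with $\Delta(\chi p')=\Delta(p')\ne0$, contrary to Lemma 4.

Modulo the relations, and up to a nonzero scalar, any factor of a monomial can be replaced by its image under $\varphi^j$. So every monomial divisible by $\vartheta_p^P$ vanishes in the quotient. Only finitely many monomials remain. ∎

### 3.2 A pairing and its Frobenius property

Call an operator on $\mathcal A$ *controlled* if, for some $C$, it maps each $\vartheta_p$ into the span of the $\vartheta_{p'}$ with $\Delta(p')\le\Delta(p)+C$. The multiplication operators $L_a$ and $R_a$ are controlled. So is the entrywise derivative $\partial L_a$.

Let $T$ be controlled and $j$ prime to $P$. By (3.2), $\varphi^{-j}T$ has finitely many nonzero diagonal entries, so it has a trace. When $T$ is a product of controlled operators, only finitely many closed paths of indices contribute. So these traces are cyclic. Define
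$$\Omega_j(a,a')=\operatorname{tr}(\varphi^{-j}L_aR_{a'}).$$
This form kills $ab-\varphi^j(b)a$ in the first variable, so it has finite rank by Lemma 6. It is $\varphi$-invariant in each variable. Let $V$ be the quotient of $\mathcal A^\varphi$ by the left kernel of $\Omega_1$.

Put $\mathcal O=\mathbb Z[\mu_N][q^{\pm1/N}]$ and $\mathcal A_{\mathcal O}=\bigoplus\mathcal O\vartheta_p$. For a prime $\mathfrak l$ of $\mathbb Z[\mu_N]$ above $\ell$, let $\mathcal O_{\mathfrak l}$ be the localization of $\mathcal O$ at $\mathfrak l\mathcal O$.

**Lemma 7.** *For almost all $\mathfrak l$, the image in $V$ of every element of $\mathcal A_{\mathcal O}^\varphi$ is an $\mathcal O_{\mathfrak l}$-combination of powers $b^\ell$ with $b\in\mathcal A^\varphi_{\mathcal O}$.*

*Proof.* Let $b,b'\in\mathcal A_{\mathcal O}^\varphi$, $\ell\nmid P$, and $T=\varphi^{-j}L_bR_{b'}$. The trace of $T^\ell$ is a finite sum over closed paths, and $\mathbb Z/\ell$ acts freely on the nonconstant ones. Therefore
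$$\Omega_{j\ell}(b^\ell,b'^\ell)\equiv\Omega_j(b,b')^\ell\pmod\ell .$$
For each $j$, fix a nonzero minor $\det\Omega_j(b_s,b'_t)$ of maximal size. For almost all $\mathfrak l$, the minor $\det\Omega_{j\ell}(b_s^\ell,b_t'^\ell)$ is then a unit of $\mathcal O_{\mathfrak l}$. By Dirichlet's theorem, all the $\Omega_j$ have the same rank. Now take $j\ell\equiv1\pmod P$ and apply Cramer's rule. ∎

### 3.3 The pairing represents traces

**Proposition 8.** *Let $\lambda:\mathcal W\to k$ be a twisted trace on a model. There is $a'\in\mathcal A$ such that, for all $a\in\mathcal A$,*
$$\lambda(a)=\operatorname{tr}(\varphi^{-1}L_aR_{a'}),\qquad\lambda(Da)=\operatorname{tr}(\varphi^{-1}(\partial L_a)R_{a'}).$$

*Proof.* We resolve $\mathcal W$ as an $(\mathcal A,\mathcal W)$-bimodule. A free bimodule $\mathcal A\otimes k^m\otimes\mathcal W$ is a free right $\mathcal W$-module on the elements $\vartheta_p\otimes\delta_i$. So it makes sense to call a right $\mathcal W$-linear map controlled. Bimodule maps are controlled. We give the basis element $1$ of $\mathcal W$ itself the degree $\Delta=0$.

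*Step 1: a resolution with a controlled contraction.* Let $\mathcal R$ be the multigraded Rees algebra of $\mathcal A$, with central variables $t$. The ring $\mathcal R\otimes\mathbb T^{op}$ is graded Noetherian. Indeed, its quotient by the variables $t$ is $\operatorname{gr}\mathcal A\otimes\mathbb T^{op}$, which is a quotient of an iterated skew polynomial ring over $\mathbb T^{op}$.

Resolve the cyclic module $\mathbb T[t]$ by finitely generated multigraded free modules, and set $t=1$. This gives a resolution of the $(\mathcal A,\mathbb T)$-bimodule $\mathbb T$ that is exact in each filtration degree. Construct a right $\mathbb T$-linear contraction inductively, sending each basis element into its own filtration degree. This contraction is controlled. Now apply $-\otimes_{\mathbb T}\mathcal W$.

*Step 2: a finite equivariant resolution.* The span $\mathcal A^+$ of the $X^v$ with $v\in\Lambda^+$ is a quantum affine space with some variables inverted. It has a finite Koszul resolution as a bimodule over itself. The torus $\mathbb T$ is an Ore localization of $\mathcal A^+$, and $\mathcal A^+\subset\mathcal A\subset\mathbb T$. So $\mathcal A\otimes_{\mathcal A^+}\mathbb T=\mathbb T$, and the higher Tor groups vanish. Hence $\mathbb T$ has a finite resolution by finitely generated free $(\mathcal A,\mathbb T)$-bimodules. This resolution splits over $\mathbb T$, so it induces one of $\mathcal W$.

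Since $P$ is invertible, Schanuel's lemma and averaging give a finite $\varphi$-equivariant resolution $(P_\bullet,\mathsf d)$ of $\mathcal W$ with
$$P_i=\mathsf e_i(\mathcal A\otimes k^{m_i}\otimes\mathcal W).$$
Here $\varphi$ acts diagonally, by a permutation matrix on $k^{m_i}$, and $\mathsf e_i$ is an invariant idempotent bimodule map.

This resolution is homotopy equivalent, through bimodule maps, to that of Step 1. So it too has a controlled contraction:
$$1=\mathsf{dh}+\mathsf{hd}+\iota\epsilon,\qquad \epsilon\iota=1,$$
where $\epsilon$ is the augmentation.

*Step 3: traces.* For a controlled $T$, let $\operatorname{tr}_\lambda T$ be the sum of the values of $\lambda$ on the diagonal entries of $\varphi_0^{-1}T$. Here $\varphi_0$ is the action on $\mathcal A\otimes k^m$. By (3.2) and the twisted trace property,
$$\operatorname{tr}_\lambda(TS)=\operatorname{tr}_\lambda(\varphi S\varphi^{-1}\,T).$$
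The maps $\mathsf d$ and $\epsilon$ commute with $\varphi$ and $L_a$. Inserting the contraction therefore gives
$$\sum_i(-1)^i\operatorname{tr}_\lambda(L_a\mathsf e_i)=\operatorname{tr}_\lambda(\epsilon L_a\iota)=\lambda(a).\tag{3.3}$$
Each $\mathsf e_i$ is a finite sum of operators $R_b\otimes(\text{matrix over }\mathcal W)$. So there is $a'\in\mathcal A$ with
$$\sum_i(-1)^i\operatorname{tr}_\lambda(T\mathsf e_i)=\operatorname{tr}(\varphi^{-1}TR_{a'})$$
for all controlled $T$ on $\mathcal A$. This proves the first formula.

Now differentiate (3.3), and subtract (3.3) for $\nabla\lambda$. The result is
$$\lambda(Da)=\sum_i(-1)^i\operatorname{tr}_\lambda\big((\partial L_a)\mathsf e_i+L_a\,D\mathsf e_i\big).$$
For an idempotent, $D\mathsf e=\mathsf e(D\mathsf e)(1-\mathsf e)+(1-\mathsf e)(D\mathsf e)\mathsf e$. Since $\mathsf e_i$ commutes with $\varphi$ and $L_a$, we get $\operatorname{tr}_\lambda(L_aD\mathsf e_i)=0$. This proves the second formula. ∎

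### 3.4 Proof of Theorem 5

Let $\mathcal Y$ be the direct sum over $\gamma$ of the spaces of $k$-valued twisted traces on $\mathcal W_\gamma$. For $\lambda\in\mathcal Y$ and $a\in\mathcal A$, define $\lambda(a)$ and $\lambda(Da)$ by summing over the components. Proposition 8 then holds for $\lambda$ by additivity. So restriction to $\mathcal A$ maps $\mathcal Y$ onto a subspace $W$ of the finite-dimensional space $V^*$.

For $b\in\mathcal A^\varphi_{\mathcal O}$, the operator $L_b$ commutes with $\varphi$ and $R_{a'}$. By cyclicity,
$$\lambda(D(b^\ell))=\ell\cdot\operatorname{tr}\big(\varphi^{-1}L_b^{\ell-1}(\partial L_b)R_{a'}\big)\in\mathfrak l\mathcal O_{\mathfrak l}.\tag{3.4}$$
This holds for all $b$, once $\mathfrak l$ avoids a finite set depending only on $\lambda$.

Suppose that $\lambda$ vanishes on $\mathcal A$. Then $\nabla\lambda=-\lambda D$ on $\mathcal A$, and this form factors through $V$. By (3.4) and Lemma 7, each of its values on $\mathcal A^\varphi_{\mathcal O}$ is divisible by almost every $\mathfrak l$. So it is zero. Thus $\nabla$ descends to $W$.

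Choose $\lambda_i\in\mathcal Y$ giving a basis of $W$, and dual elements $a_i\in\mathcal A^\varphi$. Write $\nabla\lambda_i=\sum_j\Gamma_{ij}\lambda_j$ in $W$. Every $\lambda\in\mathcal Y$ satisfies
$$\lambda(a)=\sum_i\lambda_i(a)\lambda(a_i),\qquad\lambda(Da_j)=-\sum_i\Gamma_{ij}\lambda(a_i).$$
These identities hold for the composite of $\mathbf t_\gamma$ with every $k$-linear form on its target. Hence they hold for $\mathbf t_\gamma$.

By (3.4), the vectors $(\lambda_i(b^\ell))_i$ solve $\partial Y=\Gamma Y$ modulo $\mathfrak l$. By Lemma 7 they span modulo $\mathfrak l$. So this system and its dual have zero $\ell$-curvature at almost every prime. By Katz's theorem [Ka, Theorem 13.0], such a system has regular singularities and finite local monodromy. ∎

## 4. Nahm sums and state integrals

Fix $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $c>0$. Put
$$\sigma=c\tau+d,\qquad\beta=\sqrt{\sigma/c},\qquad\tilde\beta=1/(c\beta),\qquad\tilde q^{\,s}=e(s\,\gamma\tau).$$
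For $\sigma\notin(-\infty,0]$, both $\beta$ and $\tilde\beta$ have positive real part.

On the group of points $w=(y,\nu)\in\mathbb C^r\times(\frac1{cN}\mathbb Z/\mathbb Z)^r$, define
$$x_i=e^{2\pi\beta y_i}e(\nu_i),\qquad\tilde x_i=e^{2\pi\tilde\beta y_i}e(a\nu_i+ab/2).$$
We use two kinds of translation.

- For $l\in L$, translation by $[l]=(\mathrm i\beta l,-dl/c)$ multiplies $x_i$ by $q^{l_i}$ and $\tilde x_i$ by $e(-bl_i)$.
- Translation by $\tilde\delta_i=(\mathrm i\tilde\beta\delta_i,-\delta_i/c)$ fixes $x$ and divides $\tilde x_i$ by $\tilde q$.

Let $\mathbf 1(\nu)$ be the indicator function of $(\frac d2+\frac1c\mathbb Z)^r$. For $\operatorname{Im}\tau>0$ put
$$\Psi(w)=\mathbf 1(\nu)\prod_i\frac{E(\tilde x_i;\tilde q)}{E(x_i;q)}=\prod_i\Psi_1(y_i,\nu_i).$$

**Lemma 9.** *Let $\nu\in\frac d2+\frac1c\mathbb Z$. Then $\Psi_1(y,\nu)$ extends meromorphically to all $\sigma\notin(-\infty,0]$. Its poles lie in $-\mathrm i\big((\mathbb N+\frac12)\beta+(\mathbb N+\frac12)\tilde\beta\big)$, and its zeros lie in the opposite set. In horizontal strips, locally uniformly in $\sigma$,*
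$$\Psi_1\to1\quad(\operatorname{Re}y\to-\infty),\qquad\Psi_1\sim C_\nu\,e\Big(-\frac{y^2}2-\frac{\tau-\gamma\tau}{24}\Big)\quad(\operatorname{Re}y\to+\infty),$$
*where $C_\nu\ne0$ is independent of $\tau$.*

*Proof.* Faddeev's function is
$$\Phi(z)=E(e^{2\pi\sqrt\sigma z};e(\sigma))/E(e^{2\pi z/\sqrt\sigma};e(-1/\sigma)).$$
We use its standard properties [AK, Appendix A]. It extends to $\sigma\notin(-\infty,0]$. Its poles are $\mathrm i\big((\mathbb N+\frac12)\sqrt\sigma+(\mathbb N+\frac12)/\sqrt\sigma\big)$, and its zeros are their negatives. It tends to $1$ as $\operatorname{Re}z\to-\infty$, and
$$\Phi(z)\Phi(-z)=e\big(z^2/2+(\sigma+\sigma^{-1})/24\big).$$

Define a permutation $j\mapsto j'$ of $\{0,\dots,c-1\}$ by
$$\nu+\tfrac12+\big((j'+\tfrac12)-d(j+\tfrac12)\big)/c\in\mathbb Z .$$
Multiply this by $a$, and use that $(a+1)(b+1)$ is even. This gives
$$a\nu+\tfrac{ab+1}2+\big(a(j'+\tfrac12)-(j+\tfrac12)\big)/c\in\mathbb Z .$$
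Split both infinite products in $\Psi_1$ according to residues modulo $c$. With $t_j=(j+\frac12)/c-\frac12$, the two congruences give
$$\Psi_1(y,\nu)=\prod_j\Phi\big(y/\sqrt c+\mathrm i(t_j\sqrt\sigma-t_{j'}/\sqrt\sigma)\big)^{-1}.$$
The claims follow, since $\sum t_j=0$, $\sum t_j^2=(c^2-1)/(12c)$ and $\tau-\gamma\tau=(\sigma+\sigma^{-1}-a-d)/c$. ∎

### 4.1 The state integral

Let $H$ be the operator that multiplies the character $e_{\xi,m}(w)=e(\xi\cdot y+m\cdot\nu)$ by
$$e\big(\tfrac12\xi M\xi+\tfrac d{2c}mMm\big).$$
In the variable $\nu$ this is a finite convolution. In the variable $y$ we define it by
$$\det(1+\mathrm iM)^{1/2}\int_{\mathbb R^r}e(-\tfrac12\alpha M\alpha)\,(\mathsf V\Psi)(y-M\alpha,\alpha)\,d\alpha,\tag{4.1}$$
where
$$(\mathsf V\Psi)(\eta,\alpha)=\int e^{-\pi(s-\eta)^2}e(\alpha\cdot(s-\eta))\,\Psi(s)\,ds .$$
Each $s_j$ runs along a horizontal line above the poles. A Gaussian integration shows that (4.1) has the stated effect on characters. Put $I=H\Psi$.

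**Lemma 10.** *The function $I$ is holomorphic in $(y,\sigma)$ for $\sigma\notin(-\infty,0]$ and $w$ in the tube $\mathcal D=\{A_+\operatorname{Im}y>0\}$. If all $\operatorname{Re}y_j\to-\infty$ with $\operatorname{Im}y$ fixed, then $I\to H\mathbf 1$. Whenever the right side is defined,*
$$H(e_{\xi,m}\Psi)(w)=(He_{\xi,m})(w)\cdot I\big(w+(M\xi,\,dMm/c)\big).\tag{4.2}$$

*Proof.* Lemma 9 gives $|\Psi_1(t+\mathrm ih)|\le C_he^{2\pi h[t]_+}$ for $h\ge0$. Integrate $s_j$ along $\operatorname{Im}s_j=h_j\ge0$. The integrand of (4.1) is then at most
$$C\exp2\pi\Big(\operatorname{Im}y\cdot\alpha-\sum_jh_j\min\big(\alpha_j,\,(K\alpha)_j-\operatorname{Re}y_j\big)\Big).$$
The same bound, with $\operatorname{Re}\alpha$ in place of $\alpha$, holds for complex $\alpha$ with bounded imaginary part. Take $h_j=R$ if the $j$-th minimum is positive, and $h_j=0$ otherwise.

Write $\alpha=A_+^Tt$, so that $K\alpha=A_-^Tt$. Consider the closed cone where $\min(\alpha_j,(K\alpha)_j)\le0$ for all $j$. There (2.1) gives $t\le0$. Hence
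$$\operatorname{Im}y\cdot\alpha=(A_+\operatorname{Im}y)\cdot t<0$$
at every nonzero point of this cone. By compactness of the unit sphere, for large $R$ the integrand is $O(e^{-\epsilon|\alpha|})$. The bound is uniform while the $\operatorname{Re}y_j$ are bounded above, and locally uniform in $\operatorname{Im}y$ and $\sigma$.

This gives holomorphy, and the limit follows by dominated convergence. Finally,
$$\mathsf V(e(\xi\cdot y)\Psi)(\eta,\alpha)=e(\xi\cdot\eta)\,(\mathsf V\Psi)(\eta,\alpha+\xi).$$
So (4.2) follows by translating the $\alpha$-contour. ∎

The operator $H$ commutes with translations. Also $E(x/q;q)=(1+q^{-1/2}x)E(x;q)$. So (4.2) gives, whenever all arguments lie in $\mathcal D$,
$$I(w)=I(w-[\delta_i])+q^{-K_{ii}/2}x_i\,I(w-[K\delta_i]),\tag{4.3}$$
$$I(w+\tilde\delta_i)=I(w)+\tilde q^{-1/2}(\mathsf Y_iI)(w).\tag{4.4}$$
Here
$$(\mathsf Y_iI)(w)=(H\tilde x_i)(w)\,I\big(w+(-\mathrm i\tilde\beta M\delta_i,\ adM\delta_i/c)\big).$$

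### 4.2 Recovering the Nahm sum

**Proposition 11.** *There are a finite set $\mathcal S\subset L$ and functions $C_m(x,\tau)$, $m\in\mathcal S$, with the following properties. They are independent of $\gamma$, and the $C_m$ are holomorphic for $x\in\mathbb C^r$, $\operatorname{Im}\tau>0$. Whenever $\operatorname{Im}\tau>0$ and $w+[\mathcal S]\subset\mathcal D$,*
$$\sum_{m\in\mathcal S}C_m(x,\tau)\,I(w+[m])=\sum_{n\in\mathbb N^r}\frac{\tilde q^{\,n\cdot n/2}}{(\tilde q)_n}H(\tilde x^n\mathbf 1)(w).\tag{4.5}$$

*Proof.* On functions $h:L\to\mathbb C$, define the commuting operators
$$(\mathsf R_ih)(l)=h(l)-h(l-\delta_i)-q^{l_i-K_{ii}/2}x_i\,h(l-K\delta_i).$$
By (4.3) they kill $I_w(l)=I(w+[l])$ where it is defined. Their transposes kill
$$F_x(l)=\sum_{n\in\mathbb N^r,\ Kn+l\in\mathbb Z^r}\frac{q^{nKn/2+n\cdot l}x^n}{(q)_n}.$$
Let $J_j$ be multiplication by the indicator function of $l_j\ge0$, and put
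$$\omega=\sum_{\rho\in S_r}\operatorname{sgn}(\rho)\,[\mathsf R_{\rho(1)},J_1]\cdots[\mathsf R_{\rho(r)},J_r].$$
The $j$-th factor is supported near $l_j=0$. So $\omega$ has finitely many nonzero entries, and they are polynomials in $x$. Define the left side of (4.5) to be
$$G(w)=\sum_{l,m}F_x(l)\,\omega_{l,m}\,I_w(m).$$
We verify three properties of $G$ far inside $\mathcal D$.

*(a) $G$ is periodic under $[\mathbb Z^r]$.* Replacing $w$ by $w+[\delta_j]$ has the same effect as moving the cutoff $J_j$ by one unit. The change in $J_j$ is supported in a slab. The derivations $[\mathsf R_i,\cdot]$ commute, so by antisymmetry the change in $\omega$ has the form $\sum_i[\mathsf R_i,Z_i]$, with each $Z_i$ a finite matrix. Such terms vanish between $F_x$ and $I_w$. So $G$ is periodic, and it extends to an entire periodic function.

*(b) $G$ satisfies (4.4).* A monomial $x^n$ in $\omega_{l,m}$ has $m\equiv l-Kn\pmod{\mathbb Z^r}$. So $G$ is a sum of terms $x^nI(w+[m])$ with $Mn+m\in\mathbb Z^r$. The operator $I\mapsto x^nI(\cdot+[m])$ commutes with translation by $\tilde\delta_i$. It commutes with $\mathsf Y_i$ up to the factor $e(b(Mn+m)_i)$, which equals $1$.

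*(c) $G\to H\mathbf 1$ as all $\operatorname{Re}y_j\to-\infty$.* At $x=0$, the function $F_x$ is the indicator function of $\mathbb Z^r$, and the defining sum reduces to $I_w(-\sum\delta_i)$. Now apply Lemma 10, noting that $H\mathbf 1$ is invariant under $[\mathbb Z^r]$.

By (a), $G=\sum_{n\in\mathbb Z^r}G_n$, where $G_n$ is $\tilde x^n$ times a function of $\nu$ modulo $\frac1c\mathbb Z^r$. By (b),
$$(\tilde q^{-n_i}-1)G_n=\tilde q^{-1/2}\mathsf Y_iG_{n-\delta_i}.$$
Since $\mathsf Y_i$ is invertible, $G_n=0$ unless $n\ge0$, and $G_0$ determines $G$. By (c), $G_0=H\mathbf 1$. The right side of (4.5) satisfies the same recursion and has the same initial term. ∎

Fix representatives $l$ of $L/\mathbb Z^r$ such that $A_+(l+m)>0$ for all $m\in\mathcal S$.

**Corollary 12.** *Each $f_s(\gamma\tau)$ is a linear combination, with constant coefficients, of the functions*
$$\sum_{m\in\mathcal S}C_m(q^le(l'),\tau)\;I\big([l+m]+(0,l')\big),\qquad l,l'\in L/\mathbb Z^r .$$

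*Proof.* Expand
$$\mathbf 1(\nu)=N^{-r}\sum_{n'\bmod N}e\Big(\sum_icn'_i(\nu_i-d/2)\Big).$$
At $w=[l]+(0,l')$, the right side of (4.5) becomes
$$\sum_n\frac{\tilde q^{\,nKn/2}}{(\tilde q)_n}\,N^{-r}\sum_{n'}e\Big(\tfrac{ab}2nKn+ad\,nKn'+\tfrac{cd}2n'Kn'\Big)\,e\big((an+cn')\cdot l'-(bn+dn')\cdot l\big).$$
The groups $L/\mathbb Z^r$ and $\mathbb Z^r/L^*$ are dual. Since $\det\gamma=1$, Fourier inversion in $(l,l')$ isolates the terms with $n\in s$ and $n'\in L^*$. By (2.2), the first exponential is constant on these terms. ∎

## 5. State integrals are twisted traces

Keep $\gamma$, and fix $l'$ and $\psi$ as in §2.3. In this section $\sigma$ is real, positive and small.

**Proposition 13.** *There is a model $\mathcal W_\gamma$ with a twisted trace $\mathbf t_\gamma$, valued in germs of smooth functions at $\sigma=0^+$, such that $\partial\mathbf t_\gamma=\mathbf t_\gamma D$ and*
$$\mathbf t_\gamma(X^v)=\psi(v)\,q^{Q(v)}\,e\Big(\frac{\kappa(\tau-\gamma\tau)}{24}\Big)\,I\big([\pi(v)]+(0,l')\big)\qquad\text{if }A_+\pi(v)>0.$$

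*Proof.*

*Step 1: the finite part.* Write $\zeta^s=e(-ds/c)$. Let $\mathbb F$ be the algebra with basis $W_v$, $v\in\Lambda/cN\Lambda$, and product $W_vW_{v'}=\zeta^{\langle v,v'\rangle/2}W_{v+v'}$. Put
$$g(W_v)=\psi(v-gv)W_{gv},\qquad t_{\mathbb F}(W_v)=\psi(v)\zeta^{Q(v)}.$$
By (2.5), $t_{\mathbb F}(ST)=t_{\mathbb F}(g(T)S)$.

Write the commuting elements $W_{\varepsilon_i}$ as $e(\nu_i)$. The $W_{c\varepsilon_i}$ are central, so $\mathbf 1(\nu)$ is a central idempotent. Let $\mathbf 1_*$ be the product of its $g$-translates. Iterating $t_{\mathbb F}(\mathbf 1S)=t_{\mathbb F}(g(\mathbf 1)\mathbf 1S)$ gives $t_{\mathbb F}(\mathbf 1S)=t_{\mathbb F}(\mathbf 1_*S)$. We may therefore take coefficients in $\mathbb F_*=\mathbf 1_*\mathbb F$.

*Step 2: kernels.* Take the Schrödinger representation with $[\hat v,\hat v']=\mathrm i\langle v,v'\rangle/2\pi$. Let $|z\rangle=e(-\hat z)|0\rangle$, for $z\in\Lambda_{\mathbb R}$, be Gaussian coherent states. Let $\hat g$ be a metaplectic operator for $g$. We let $g$ act on $\mathbb F_*$-valued operators by $\operatorname{Ad}\hat g\otimes g$.

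For a homogeneous bi-Lipschitz map $\rho$ of $\Lambda_{\mathbb R}$, let $\mathcal W(\rho)$ consist of the germs of smooth families of $\mathbb F_*$-valued operators $T$ with the following property. There is $R>0$ such that, for every $\epsilon>0$ and all sufficiently small $\sigma$,
$$\|\partial^j\langle z|T|z'\rangle\|\le C_j(\sigma)\,e^{\epsilon|z|-R|z-\rho(z')|}\qquad(j\ge0),$$
with $C_j$ locally bounded for $\sigma>0$. Operators are composed by integrating their kernels, and $\mathcal W(\rho)\mathcal W(\rho')\subset\mathcal W(\rho\rho')$. Put $\mathcal W=\mathcal W_\gamma=\mathcal W(\mathrm{id})$.

Gaussian integration shows that $\hat g\in\mathcal W(g)$. Since $\beta\to0$, it also shows that $X^v=e^{2\pi\beta\hat v}W_v$ lies in $\mathcal W$. These elements define $\mathbb T\to\mathcal W$.

Suppose $F$ is holomorphic on $|\operatorname{Im}y|\le1$ and $|F(t+\mathrm ih)|\le Ce^{-2\pi h\,s(t)}$, with $s$ Lipschitz. Then
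$$|\langle z|F(\hat\varepsilon_i)|z'\rangle|\le C'e^{-R\,|z-z'+s(\langle\varepsilon_i,z'\rangle)\varepsilon_i|},\tag{5.1}$$
where $R>0$ depends on $F$ only through the Lipschitz constant. To see this, use a realization in which $\hat\varepsilon_i$ is a coordinate. The kernel is a Gaussian in the components of $z-z'$ transverse to $\varepsilon_i$, times an integral of the type $\mathsf VF$. Move its contour to $\operatorname{Im}y=\pm1$.

Regard $\Psi$ as an operator by setting $y_i=\hat\varepsilon_i$. For small $\sigma$, the function $\Psi_1$ has no zeros or poles in $|\operatorname{Im}y|\le2$. By Lemma 9 and Cauchy's estimates, $h=-\partial\log\Psi$ and all its $\sigma$-derivatives are bounded there. So (5.1) gives
$$h\in\mathcal W,\qquad\Psi^{-1}\hat g\in\mathcal W(\chi),\qquad\hat g^{-1}\Psi\in\mathcal W(\chi^{-1}).$$
Hence $\varphi(T)=\Psi^{-1}g(T)\Psi$ is an automorphism of $\mathcal W$.

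With $m_i=\langle\varepsilon_i,v\rangle$, a contour shift gives
$$\Psi^{-1}X^v\Psi=X^v\,\frac{\Psi(w)}{\Psi(w+[m])}=X^v\prod_i\frac{E(q^{m_i}X^{\varepsilon_i};q)}{E(X^{\varepsilon_i};q)}.$$
Each quotient is a finite product of factors $(1+q^{j+1/2}X^{\varepsilon_i})^{\pm1}$, and these lie in $\mathcal W$. So $\varphi$ agrees on $\mathcal A$ with the automorphism of §2.3.

*Step 3: periodicity.* Put
$$U=\Psi^{-1}g(\Psi^{-1})\cdots g^{P-1}(\Psi^{-1})\,\hat g^P .$$
This is a bounded operator, and $\varphi^P$ is $\operatorname{Ad}U$ composed with an automorphism of $\mathbb F_*$. The automorphism $\varphi^P$ fixes $\mathcal A$, and hence every $X^v$. So $U$ commutes with $X^{cNv}=e^{2\pi\beta cN\hat v}$ for all $v\in\Lambda$.

Consider the entire function $v\mapsto\langle z|e(\hat v)Ue(-\hat v)|z'\rangle$ on $\Lambda_{\mathbb C}$. It is bounded when $\operatorname{Im}v$ is bounded, and it is periodic under $\mathrm i\beta cN\Lambda$. So it is constant, and $U\in\mathbb F_*$ by irreducibility. It follows that $\varphi^P$ acts only on the factor $\mathbb F_*$. Since it fixes every $X^v$, we get $\varphi^P=1$ on $\mathcal W$.

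It also follows that $\sum_{j<P}\varphi^j(h)=(\partial U)U^{-1}$ lies in $\mathbb F_*$. We compute it from its expectation in the state $|tz\rangle$ as $t\to\infty$, where $\langle\varepsilon_{i,t'},z\rangle<0$ for all $i,t'$.

By Lemma 9, the $i$-th summand of $h$ tends to $0$ as $y_i\to-\infty$. As $y_i\to+\infty$ it tends to $\mu=\partial\log e((\tau-\gamma\tau)/24)$. The kernel bounds and dominated convergence give
$$\sum_{j<P}\varphi^j(h)=\mu\cdot\#\{(i,j):0\le j<P,\ \langle\varepsilon_i,\chi^{-j}z\rangle>0\}.$$
Here $\langle\varepsilon_i,\chi^{-j}z\rangle$ is nonzero, and it is positive exactly when the tropical coefficient of $Y_i(j)$ is a negative monomial.

Nakanishi's dilogarithm identity ([N2]; see [KN, §2.5]) says that the number of negative monomials in a period equals $\frac6{\pi^2}\sum_{i,j}\mathscr L\big(Y_i(j)/(1+Y_i(j))\big)$, for every positive solution. Apply it to the constant solution $Y_i=(1-z_i)/z_i$. We obtain
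$$\sum_{j<P}\varphi^j(h)=P\kappa\mu .\tag{5.2}$$
In particular $\kappa$ is rational.

*Step 4: the derivation and the trace.* Put $h_1=\frac1P\sum_{j<P}j\,\varphi^j(h)$. By (5.2), $\varphi(h_1)-h_1=h-\kappa\mu$. We also have $\partial\varphi(T)=\varphi(\partial T)+[h,\varphi(T)]$. So the derivation $D=\partial+[h_1,\cdot]$ commutes with $\varphi$.

Let $t_0=\int\langle z|\hat g^{-1}|z\rangle\,dz$. Since $1-g$ is invertible, this is a convergent, nonzero Gaussian integral. Put
$$t(T)=t_0^{-1}\int t_{\mathbb F}\big(\langle z|\hat g^{-1}T|z\rangle\big)\,dz,\qquad\operatorname{Tr}(T)=t(\Psi T).$$
By Lemma 4, $|z-\chi^{-1}z|\ge\epsilon_0|z|$ for some $\epsilon_0>0$. So $\operatorname{Tr}$ converges absolutely on $\mathcal W$, with all derivatives. Fubini's theorem gives
$$\operatorname{Tr}(ST)=t(g(T)\Psi S)=\operatorname{Tr}(\varphi(T)S).$$
Therefore
$$\operatorname{Tr}(DT)=\operatorname{Tr}\big(\partial T+(h_1-\varphi(h_1))T\big)=\partial\operatorname{Tr}(T)+\kappa\mu\operatorname{Tr}(T).$$
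So $\mathbf t_\gamma=e(\kappa(\tau-\gamma\tau)/24)\operatorname{Tr}$ satisfies $\partial\mathbf t_\gamma=\mathbf t_\gamma D$.

*Step 5: the values.* Twisted cyclicity and (2.5) force the continuous factor of $t$ to take the value $e(Q(v))$ on $e^{2\pi\hat v}$, for all $v\in\Lambda_{\mathbb C}$. By (2.6), the identity
$$t(F\,X^v)=\psi(v)q^{Q(v)}\,(HF)\big([\pi(v)]+(0,l')\big)\tag{5.3}$$
then holds, with coefficients in $\mathbb F$, for every character $F=e_{\xi,m}$.

The function $F=\Psi e^{-\epsilon\, y\cdot y}$ has Fourier transform $O(e^{-2\pi|\xi|})$. For real $\xi$, the integrals on both sides of (5.3) are absolutely bounded by $Ce^{O(\beta)|\xi|}$. So for small $\sigma$, (5.3) holds for this $F$ by superposition. The estimates in (5.1) and in Lemma 10 are uniform as $\epsilon\to0$. Hence (5.3) holds for $F=\Psi$. ∎

## 6. Proofs of the main results

We use the unbounded denominators theorem of Calegari, Dimitrov and Tang in two forms [CDT, Theorems 1.0.1 and 7.3.3].

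- **(U1)** A holomorphic modular form of integral weight for a finite-index subgroup of $SL_2(\mathbb Z)$, with expansion in $\mathbb Z[[q^{1/n}]]$, is modular for a congruence subgroup.
- **(U2)** Let $\mathcal H$ be a finite-dimensional space of holomorphic functions on the upper half-plane, stable under $SL_2(\mathbb Z)$ in an integral weight. Suppose its elements are power series in some $q^{1/n}$. Then every element of $\mathcal H\cap\mathbb Z[[q]]$ is a modular form for a congruence subgroup.

### Proof of Theorem 1

For each $l'$, apply Theorem 5 to the models of Proposition 13, for all $\gamma$ with $c>0$. Let $l\in L$ satisfy $A_+l>0$, and choose $v$ with $\pi(v)=l$. Consider
$$e\big(\kappa(\tau-\gamma\tau)/24\big)\,I\big([l]+(0,l')\big).\tag{6.1}$$
For small $\sigma>0$, this is a fixed $k$-linear combination of the components of a solution of a fixed differential system. Only the solution depends on $\gamma$.

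By Lemma 10, the function (6.1) is holomorphic for $\sigma\notin(-\infty,0]$. Continue it, along a path avoiding the singularities of the system, to a half-plane $\operatorname{Im}\tau>T_0$ that contains none of them. By Theorem 5, all solutions there are meromorphic at $q=0$ in a fixed root $q^{1/n}$. So as $\gamma$ varies, the functions (6.1) lie in one finite-dimensional space of Laurent series in $q^{1/n}$.

Put $\hat f=q^{-\kappa/24}f_s$. By Corollary 12, $\hat f(\gamma\tau)$ is a constant linear combination of products of the functions (6.1) with the finitely many fixed series $q^{-\kappa/24}C_m(q^le(l'),\tau)$. By (2.2), $\hat f\in q^{\alpha}\mathbb Z[[q]]$ for some $\alpha\in\mathbb Q$, which handles the matrices with $c=0$.

Hence the functions $\hat f\circ\gamma$, for $\gamma\in SL_2(\mathbb Z)$, span a finite-dimensional space $\mathcal H_0$. Its elements are holomorphic on the upper half-plane and are Laurent series, with finite principal part, in a fixed root of $q$.

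Choose $m\geq1$ with $m\alpha\in\mathbb Z$, and let $\eta$ be Dedekind's function. For large $j$, apply (U2) to $\eta^{24j}$ times the span of the products of $m$ elements of $\mathcal H_0$. It shows that $\hat f^m$ is invariant under a congruence subgroup. On that subgroup $\hat f$ transforms by a character of finite order. So $\hat f$ is invariant under a subgroup of finite index. Applying (U1) to $\eta^{24j}\hat f$ finishes the proof. ∎

### Proof of Corollary 2

Let $I_X=2-C(X)$, and put
$$A_+(z)=1+z^2-z\,(1\otimes I_Y),\qquad A_-(z)=1+z^2-z\,(I_X\otimes1).$$
Then (1.2) holds and $K=C(X)\otimes C(Y)^{-1}$.

For diagrams of type ADE the Y-system is periodic by [Ke], and $\kappa=r(X)r(Y)h(X)/(h(X)+h(Y))$ by [N1]. A solution for $T_n$ is a symmetric solution for $A_{2n}$, and $h(T_n)=h(A_{2n})$. So both facts extend to tadpoles. Theorem 1 now applies unless both diagrams are tadpoles.

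In that case the vertex $o$ carrying both loops has diagonal entry $1-z+z^2$ in both matrices, so the pair is not of the form required in (1.1). Multiply row $o$ of both matrices by $1+z$. The new pair has the required form with $r_o=3$. It satisfies (1.2) and has the same $K$. It remains to prove that it is periodic. By [M1] we may check this on its T-system, whose terms are cluster variables.

Let $S(u)$ be the T-variable at $o$. Setting $T_o(u)=S(u)S(u+1)$ gives a symmetric solution of the T-system of $(A_{2r(X)},A_{2r(Y)})$. That solution has some even period $\Omega$. In particular,
$$S(\Omega)S(\Omega+1)=S(0)S(1).$$
The right side is a product of initial variables. By the Laurent phenomenon, $S(\Omega)=\lambda S(0)$ for a Laurent monomial $\lambda$. Then $S(u+\Omega)=\lambda^{(-1)^u}S(u)$, and so $S(j\Omega)=\lambda^jS(0)$ for all $j\in\mathbb Z$.

A Laurent monomial with a negative exponent is not Laurent after mutation at the corresponding vertex, so it is not a cluster variable. Hence $\lambda=1$, and the system is periodic. ∎
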